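# Pontryagin classes of Zoll manifolds of quaternionic type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Zoll manifold of type $\mathbb H\mathrm P^n$, $n\ge2$, has the Pontryagin classes of $\mathbb H\mathrm P^n$. Hence there are only finitely many such manifolds in each dimension, up to diffeomorphism, and a Zoll manifold homotopy equivalent to $\mathbb H\mathrm P^n$ is PL homeomorphic to it.

## 1. Introduction

On a compact rank one symmetric space, all geodesics are periodic with the same least period. In 1903 O. Zoll found non-round metrics on $S^2$ with this property, and such Riemannian manifolds now bear his name. It is an old question whether a manifold other than the symmetric ones can carry a Zoll metric, cf. [Be], [RW]. The basic restriction is due to R. Bott [B1] and H. Samelson [Sa]: a simply connected Zoll manifold has the integral cohomology ring of a rank one symmetric space.

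A Zoll manifold $M$ is *of type* $\mathbb H\mathrm P^n$ if it is simply connected and $H^*(M;\mathbb Z)=\mathbb Z[u]/(u^{n+1})$ with $\deg u=4$. This condition leaves much room. For every $n\ge2$, infinitely many smooth manifolds, distinguished by their Pontryagin classes, are even homotopy equivalent to $\mathbb H\mathrm P^n$ [EK], [H]. To our knowledge, they have been excluded only under extra hypotheses on the metric:

(i) Blaschke manifolds of type $\mathbb H\mathrm P^2$ are diffeomorphic to $\mathbb H\mathrm P^2$, by L. Kramer and S. Stolz [KS]. A proof that all Blaschke manifolds are symmetric has recently been announced [O].

(ii) Zoll manifolds of type $\mathbb H\mathrm P^2$ with an entire Grauert tube are symmetric, by K. Song [So].

Closedness of the geodesics through one point is not enough, as Z. Tang and W. Zhang showed for $n=2$ [TZ]. We determine the Pontryagin classes for all Zoll metrics and all $n\ge 2$.

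**Theorem 1.1.** *Let $M$ be a Zoll manifold of type $\mathbb H\mathrm P^n$, $n\ge2$. Exactly one generator $u$ of $H^4(M;\mathbb Z)$ satisfies $P^1u=2u^2$ modulo $3$, and for this generator*
$$p(M)=(1+u)^{2n+2}(1+4u)^{-1}.$$

Surgery theory [W] turns this into a classification statement. Only finitely many simply connected homotopy types have the given cohomology ring, because the attaching map of each cell lies in a group of rank one and is fixed modulo torsion by the cup product. In each homotopy type, the Pontryagin classes determine the smooth normal invariant up to finite ambiguity. They determine the PL normal invariant exactly, since $[\mathbb H\mathrm P^n,G/PL]$ is torsion-free. The condition on $P^1u$ is preserved by homotopy equivalences, and $L_{4n+1}(\mathbb Z)=0$. We thus obtain:

**Theorem 1.2.** *For each $n\ge2$ there are only finitely many diffeomorphism classes of Zoll manifolds of type $\mathbb H\mathrm P^n$. Every homotopy equivalence from a Zoll manifold to $\mathbb H\mathrm P^n$ is homotopic to a PL homeomorphism.*

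Our proof starts from the circle-equivariant Morse theory of the free loop space, as in M. Radeschi and B. Wilking [RW]. The negative bundles of all iterated geodesics are built from one bundle $V$, which is self-dual up to a twist. We recover the Chern character of $V$ on the unit tangent bundle as a $3$-adic limit of Euler classes. These classes are closely related to the $p$-adic Gamma classes of S. Bai, D. Pomerleano and P. Seidel [BPS], whose conjecture we do not use.

The limit can be computed once the length filtration in equivariant cohomology is known to be standard. This is Theorem 2.3, which we prove with holomorphic discs in the symplectic cut of $TM$, cf. M. Audin [A]. The comparison of such discs with the length filtration follows ideas of [AS] and [CL].

We do not determine the homotopy type of $M$. Nor does the method settle the case of the Cayley plane. There the bundle $B$ below has rank $7$, and the cohomology ring of its sphere bundle no longer determines its Pontryagin classes.

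## 2. Proof of Theorem 1.1

### 2.1. The negative bundles

Normalize the period to be $1$. The group $G=\mathbb R/\mathbb Z$ acts freely on the unit tangent bundle $UM$ by the geodesic flow $\phi$. The quotient $C$ has dimension $8n-2$. The Liouville form $\alpha$ is a connection, and $d\alpha$ descends to a symplectic form on $C$. Its class is $\omega=c_1(L)$, where $L_c$ consists of the functions $g$ on the orbit $c$ with $g(\phi_\theta p)=e^{2\pi i\theta}g(p)$.

The odd cohomology of $UM$ is $\mathbb Z$ in degrees $4n+3,4n+7,\dots,8n-1$. The Gysin sequence and Poincaré duality then show that $H^*(C;\mathbb Z)$ is free of rank $2n(n+1)$ and lies in even degrees (cf. [So]). Moreover,
$$H^*(C;\mathbb Z)/\omega=H^{ev}(UM;\mathbb Z)=\mathbb Z[u]/\big((n+1)u^n,u^{n+1}\big),\qquad \omega\text{ is injective in degrees}\le4n.\tag{1}$$

Let $\Lambda$ be the space of $H^1$ loops in $M$, with energy $E=\int_0^1|\dot\gamma|^2$, and put $\Lambda_m=\{E<(m+\frac12)^2\}$. Then $\Lambda_0\simeq M$. The $m$-fold geodesics form a critical manifold $K_m\cong UM$, which is non-degenerate because the nullity is $8n-1$. Let $N_m$ be its negative bundle and $\lambda_m$ its index. The bundle $N_1$ descends to a bundle $B$ on $C$. Let $\chi$ be the character of $G$ such that $L$ pulls back to $\chi^m$ on $K_m$, and put $t=c_1(\chi)$.

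**Lemma 2.1.** *The bundle $V=B^{\mathbb C}\oplus TC$ satisfies*
$$V\cong\bar V\otimes L,\qquad N_m^{\mathbb C}\cong B^{\mathbb C}\oplus\bigoplus_{j=1}^{m-1}V\otimes\chi^{-j}.$$
*Moreover $\lambda_m=3+(m-1)(4n+2)$ and $c_1(C)=(2n+1)\omega$.*

*Proof.* As in Bott's iteration theory [B2], let $V_\vartheta\to C$ be the negative bundle of the twisted Jacobi operator $-(\nabla-2\pi i\vartheta)^2-R(\cdot,\dot\gamma)\dot\gamma$ on periodic complex normal fields. All normal Jacobi fields are periodic, so this operator is invertible for $0<\vartheta<1$.

At $\vartheta=0$ its kernel is $TC\otimes\mathbb C$. The $\vartheta$-derivative of its Hermitian form at a Jacobi field $a+ib$ is $4\pi\,d\alpha(a,b)$, which is negative on $T^{1,0}C$ and positive on $T^{0,1}C$. Hence $V_\vartheta\cong V$ for $0<\vartheta<1$.

Conjugation followed by multiplication with $L$ gives $\bar V_\vartheta\otimes L\cong V_{1-\vartheta}$. Decomposing fields along an $m$-fold geodesic under $\mathbb Z/m$ gives the summands $V_{j/m}\otimes\chi^{-j}$.

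In particular $\lambda_2\ge\lambda_1+2$, so $\lambda_1$ is the lowest degree in which $H_*(\Lambda,M)\ne0$, namely $3$. The formula for $c_1(C)$ follows from the self-duality of $V$. ∎

The pull-back of $TC\oplus\mathbb C$ to $UM$ is that of $TM^{\mathbb C}$. Hence
$$\mathrm{ch}(V)=\mathrm{ch}(B^{\mathbb C})+\mathrm{ch}(TM^{\mathbb C})-1\quad\text{on }UM.\tag{2}$$

### 2.2. The length filtration

As $UM$ is simply connected, $N_m$ has a Thom class $\tau_m$, and
$$H_G^*(\Lambda_m,\Lambda_{m-1})=\tau_m\cdot H^*(C)[t]/(\omega-mt).\tag{3}$$
These groups lie in odd degrees. So the groups $H^*_G(\Lambda,\Lambda_{m-1})$ form a filtration of $H_G^*(\Lambda,M)$ with quotients (3). Let $\delta:H^*(M)[t]\to H_G^{*+1}(\Lambda,M)$ be the coboundary.

**Lemma 2.2.** *With coefficients in $\mathbb Z_{(3)}$, the kernel of $\delta$ is $\mathbb Z_{(3)}[t]$. If $\xi\in H_G^*(\Lambda,M)$ has degree at most $d$, and $\nu(d)$ is the largest power of $3$ not exceeding $d$, then $\nu(d)\,t\,\xi\in\operatorname{im}\delta$.*

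*Proof.* In the minimal free associative resolution of $\mathcal A=\mathbb Z_{(3)}[u]/(u^{n+1})$, all generators other than $u$ have degree at least $4n+3$. There is thus no obstruction to mapping it to the cochain algebra of $M$, which is therefore quasi-isomorphic to $\mathcal A$.

By Jones's theorem [J], $H_G^*(\Lambda)$ is the negative cyclic homology of $\mathcal A$, compatibly with $t$. (The comparison map exists over any principal ideal domain [U]. It is an isomorphism over fields, hence over $\mathbb Z_{(3)}$ by finiteness of type.)

Grade the normalized complex by the total exponent $k$ of $u$. The part with $k=0$ is $\mathbb Z_{(3)}[t]$. The part with exponent $k>0$ lies in degrees at least $3k$. Its homology is killed by $kt$, by the Cartan homotopy formula [Go] for the derivation $u\partial_u$. Both claims follow from the exact sequence of $(\Lambda,M)$. ∎

Over $\mathbb Q$, the ring in (3) is $H^*(C;\mathbb Q)$ with $t=\omega/m$. The spaces $S_m=H_G^{ev}(\Lambda_m;\mathbb Q)$ form a decreasing chain in $S_0=\mathbb Q[u,t]/(u^{n+1})$, and $S_m$ is the kernel of the coboundary
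$$\delta_m:S_{m-1}\to H^*(C;\mathbb Q).$$

We describe $\delta_1$. Let $\pi:Z\to C$ be the sphere bundle of $B$, and let $e$ be half its vertical Euler class. Then $\pi_*e=1$ and $4e^2=p_1(B)$. The equivariant attaching map of $N_1$ descends to $\rho:Z\to M$, and $\delta_1=\pi_*\rho^*$ on $H^*(M)$.

The group $H^3_G(\Lambda;\mathbb Z)$ is generated by the integral over $G$ of the pull-back of $u$ under $\gamma\mapsto\gamma(0)$. It is therefore killed by $t$. So $\omega\tau_1$ lies in the image of the integral coboundary, and $\delta_1u=\pm\omega$. Orienting $B$ suitably, we get
$$\rho^*u=v+\omega e,\qquad v\in\tfrac12H^4(C;\mathbb Z).\tag{4}$$
The map $\gamma\mapsto\gamma(0)$ extends over the disc bundle of $N_1$, so $v$ pulls back to $u$ on $UM$. By (1), $\omega$ and $v$ generate $H^*(C;\mathbb Z_{(3)})$.

The following result is proved in Section 3.

**Theorem 2.3.** *For suitable signs of $u$ and of the $\tau_m$:*

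(a) *the relations between $\omega$ and $v$ depend only on $n$, and $p_1(B)=4v-\omega^2$, $P^1u=2u^2$;*

(b) *the subspaces $S_m\subset S_0$ and the maps $\delta_m$ depend only on $n$ and $m$.*

For $0\le a\le n$, the class $v^a\tau_m$ has degree less than $\lambda_{m+1}$. It thus extends uniquely to $\tau_{m,a}\in H_G^*(\Lambda,\Lambda_{m-1};\mathbb Z_{(3)})$. By Lemma 2.2 there is a unique $f_{m,a}\in uS_0$ with
$$\delta f_{m,a}=t\,\tau_{m,a}\quad\text{over }\mathbb Q.\tag{5}$$

*The polynomials $f_{m,a}$ are the same for $M$ and for $\mathbb H\mathrm P^n$.* For $a<n$, equation (5) has degree less than $\lambda_{m+1}$, so it just says that $f_{m,a}\in S_{m-1}$ and $\delta_mf_{m,a}=tv^a$. For $a=n$, the relation of degree $4n$ in $H^*(C;\mathbb Q)$ expresses $\tau_{m,n}$ through the other $\tau_{m,a}$.

### 2.3. The threefold iteration

We now use coefficients in $\mathbb Z_{(3)}$, and mark objects belonging to the standard $\mathbb H\mathrm P^n$ by a superscript $0$.

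Let $\Lambda'$ be $\Lambda$ with $G$ acting at triple speed. Formula (3) holds for $\Lambda'$ with $\omega-3mt$ in place of $\omega-mt$. There is a natural map $\sigma$ from the equivariant cohomology of $\Lambda$ and its subpairs to that of $\Lambda'$. It commutes with $\delta$, and $\sigma(t)=3t$. The threefold iteration $\varphi:\Lambda'\to\Lambda$ is equivariant and is the identity on $M$.

Let $q=3m=3^r$. The map $\varphi$ sends $\Lambda_{m-1}$ into $\Lambda_{q-1}$, and identifies $N_m$ with the $\mathbb Z/3$-invariant part of $N_q$. By Lemma 2.1, $\varphi^*\tau_{q,0}$ restricts to $\mathcal E\tau_m$ on $(\Lambda'_m,\Lambda'_{m-1})$, where
$$\mathcal E=\pm\prod_{\substack{0<j<q\\ j\equiv1\ (3)}}\ \prod_i\,(jt-x_i)\tag{6}$$
and the $x_i$ are the Chern roots of $V$. By (1) and (3) we can write a finite sum
$$\varphi^*\tau_{q,0}=\sum_{k\ge m,\ a}c_{k,a}\,\sigma\tau_{k,a},\qquad c_{k,a}\in\mathbb Z_{(3)}[t],\qquad \sum_ac_{m,a}v^a=\mathcal E .$$
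Multiplying by $3t$ and using (5) gives $3f_{q,0}=\sum c_{k,a}\,\sigma f_{k,a}$. This identity also holds for $\mathbb H\mathrm P^n$. Hence the class
$$\xi=\varphi^*\tau^0_{q,0}-\sum c_{k,a}\,\sigma\tau^0_{k,a}$$
satisfies $t\xi=0$ over $\mathbb Q$.

Now $\xi$ is a $\mathbb Z_{(3)}[t]$-combination of classes $\sigma\tau^0_{k,a}$ of degree at most $\lambda_q$. By Lemma 2.2, $3\nu(\lambda_q)t\xi=\delta g$ for some $g$ divisible by $u$. As $\delta$ is rationally injective on such elements, $g=0$. Restricting to level $m$ and putting $t=1$, we obtain
$$3\nu(\lambda_q)\,(\mathcal E-\mathcal E^0)\in(\omega-q)\,H^*(C;\mathbb Z_{(3)}),\qquad \nu(\lambda_q)\le(4n+2)q.\tag{7}$$

By (1), $H^*(C;\mathbb Q)/\omega^3$ has the basis $\omega^jv^a$ with $j\le2$, $a<n$. Let $\ell_a(y)$ be the coefficient of $v^a$ in $y$, evaluated at $\omega=q$. Write $O(q^j)$ for a number of $3$-adic valuation at least $jr-c$, with $c$ independent of $r$. On the right-hand side of (7), $\ell_a$ is $O(q^3)$. Therefore
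$$\ell_a(\mathcal E-\mathcal E^0)=O(q^2).\tag{8}$$

Put $s_k=\sum_ix_i^k$ and $z_k=\sum_jj^{-k}$, with $j$ as in (6). These $j$ form the subgroup of $(\mathbb Z/q)^\times$ generated by $4$. So $z_k\equiv(4^{kq/3}-1)/(4^k-1)$ modulo $q$, and $z_k$ has valuation exactly $r-1$. Up to sign and a unit common to $\mathcal E$ and $\mathcal E^0$,
$$\mathcal E=\exp\Big(-\sum_{k\ge1}z_ks_k/k\Big).$$
By (8) with $a=0$, the two signs agree for large $r$. By homogeneity, $\ell_a(s_k)=O(q)$ unless $k=2a$, and $\ell_a(s_{2a})$ does not depend on $q$. For $0<a<n$, (8) thus gives
$$z_{2a}\,\ell_a(s_{2a}-s^0_{2a})=O(q^2).$$
Letting $r\to\infty$, we conclude that $s_{2a}\equiv s^0_{2a}$ modulo $\omega$.

By (2) and Theorem 2.3(a), the classes $p_1,\dots,p_{n-1}$ of $M$ are those of $\mathbb H\mathrm P^n$. The signature theorem then determines $p_n$. This proves Theorem 1.1. ∎

## 3. Proof of Theorem 2.3

We first express all the maps $\delta_m$ through holomorphic spheres of degree one in a compactification of $TM$. We then show that the count of these spheres is standard.

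### 3.1. A residue formula

Write $TM\setminus M=(0,\infty)\times UM$, with radial coordinate $r$. Choose an almost complex structure $J_0$ which sends $\partial_r$ to the geodesic vector field, preserves the contact distribution, and is compatible with $d\alpha$ on it. For $r\le1$ we take the structure defined by the Levi-Civita connection, which extends over $M$. For $r\ge2$ we take one lifted from $C$. The end of $TM$ is then a punctured disc bundle in $L$, with radius $e^{-2\pi r}$, and $J_0$ extends to the closed manifold $X=TM\cup C$.

The form $d(k(r)\alpha)$ is symplectic on $X$ and tames $J_0$, provided $k'>0$, $k=r$ near $0$, and $k=1-e^{-4\pi r}$ near $\infty$. Its class is Poincaré dual to $C$, and we again call it $\omega$. The zero section $M$ is a $3$-connected Lagrangian.

The *degree* of a sphere, or of a disc with boundary on $M$, is its intersection number with $C$, which equals its area. By Lemma 2.1, $c_1(X)=(2n+2)\omega$. So $(X,M)$ is monotone, and a disc of degree $j$ has Maslov index $j(4n+4)$.

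We use the classical theory of holomorphic curves in this setting ([MS, Ch. 3–6, 10]; for discs [F], [BC], [FOOO, Ch. 8]). Specifically:

- Gromov compactness holds.
- For generic data, the moduli spaces are oriented manifolds of the expected dimension, with evaluation maps in general position.
- Near a regular curve with one interior node, the compactified moduli space is the oriented product of the nodal stratum and a disc of gluing parameters.

For a generic $J$ near $J_0$, the spheres of degree one, or *lines*, form a closed manifold. Let $\mathcal L$ be the fibre square of the universal line. It has dimension $12n+2$. Its evaluation map defines a symmetric class $\epsilon_0\in H^{4n-2}(X\times X)$, and hence an operator $Q$ on $H^*(X;\mathbb Q)$. For $f\in S_0$ and $y\in H^*(X;\mathbb Q)$, put
$$\Psi_m(f,y)=m!\,t^m\int_Mf\cdot Q\frac1{t-\omega}\,Q\frac1{2t-\omega}\cdots Q\frac1{mt-\omega}\,y\ \in\mathbb Q[t,t^{-1}].$$

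**Proposition 3.1.** *For $f\in S_{m-1}$, with a sign independent of $f$ and $y$,*
$$\operatorname{Res}_{t=0}\Psi_m(f,y)=\pm\frac1m\int_C\delta_m(f)\,y .$$

*Proof. Step 1: a Schwarz lemma.* Write points of the unit disc $D$ as $z=e^{-2\pi(s+i\theta)}$. Let $w:(D,\partial D)\to(X,M)$ be $J_0$-holomorphic of degree $j$, with $w^{-1}(C)\subset\{0\}$ and boundary loop $\gamma$.

Where $r\circ w$ is positive, its Laplacian is $w^*d\alpha\ge0$. So $r\circ w$ is subharmonic on $D\setminus0$. Near $0$, the fibre component of $w$ is a holomorphic section of the pull-back of $L$, with a zero of order $j$. Thus $r\circ w-js$ is bounded, subharmonic and zero on $\partial D$, hence non-positive. On $\partial D$, the Cauchy–Riemann equation gives $\partial_s(r\circ w)=|\dot\gamma|$. Therefore
$$|\dot\gamma|\le j.\tag{9}$$
If $\gamma\in K_j$, Hopf's lemma gives $r\circ w=js$ and $w^*d\alpha=0$. Then $w$ is the disc $w_p(s,\theta)=js\,\phi_{j\theta}(p)$ with $p=\dot\gamma(0)/j$.

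Let $W\subset\Lambda_m$ be the stable manifold of $K_m$ for the negative gradient flow, and let $c:W\to C$ assign the limiting geodesic. For a small $\eta>0$, define open invariant sets
$$Y'=(\Lambda_m\setminus W)\times X,\qquad Y=Y'\cup\{(\gamma,x):\gamma\in W,\ \operatorname{dist}(x,c(\gamma))<\eta\}.$$
By the above, $\mathrm{ev}(w)=(\gamma,w(0))$ lies in $Y'$ if $j<m$, and in $Y$ if $j=m$.

*Step 2: equivariant cycles.* Consider stable discs of degree $j\le m$ whose main component is parametrized by $D$. A $J_0$-holomorphic one has an effective divisor of degree $j$ on $D$. It consists of the intersections of the main component with $C$ and the attaching points of bubble trees, weighted by their degrees. Let $\mu_0(w)\in\mathbb C^m$ be the first $m$ power sums of this divisor. They vanish only for the divisor $j\cdot0$.

To extend $\mu_0$ to other maps, let $\Theta_l=d(k_l(r)\alpha)$, where $k_l$ is non-decreasing, zero for $r\le l$, and one near $C$. This is a Thom form for $C$, non-negative on $J_0$-complex lines. Put
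$$\mu_l(w)=\Big(\int z^k\,w^*\Theta_l\Big)_{k=1,\dots,m}.$$
This function is continuous under Gromov convergence.

Suppose $J_0$-holomorphic $w_l$ converge to $w$ as $l\to\infty$. The non-negative measures $w_l^*\Theta_l$ then concentrate at the divisor of $w$, with the correct masses. Hence $\mu_l\to\mu_0$ uniformly on the compact space of $J_0$-holomorphic stable discs of degree at most $m$.

Approximate $BG$ by $\mathbb C\mathrm P^N$, with $N$ larger than all degrees occurring below. The associated disc bundle $\mathcal D$ has Euler class $t$, and $\mu_l$ takes values in a vector bundle with Euler class $m!\,t^m$. Fix $l$ large. Then choose generically $J$ close to $J_0$, a small section $\beta$ of this vector bundle, and small inhomogeneous terms $\psi_b$ supported in $\frac12<|z|<1$. Define
$$\mathcal M_j=\{(b,w):\ w:(\mathcal D_b,\partial\mathcal D_b)\to(X,M),\ \deg w=j,\ \bar\partial_Jw=\psi_b,\ \mu_l(w)=\beta(b)\}.$$
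Its dimension is $2N+4n+j(4n+4)-2m$.

By compactness, all its elements and their limits are close to $J_0$-holomorphic stable discs with divisor $j\cdot0$. So there is no bubbling near the boundary. By Step 1, $\mathrm{ev}$ has relatively compact image in the Borel construction of $Y$, and of $Y'$ if $j<m$. We may factor $\mathrm{ev}$, up to a small homotopy, through a finite-dimensional manifold, by embedding $M$ in a Euclidean space and truncating Fourier series.

A limit has sphere trees of degrees $d_i$ at interior points $z_i$, and each tree adds $d_iz_i^k$ to the $k$-th moment. There are three cases.

- If $z_i\ne0$, we remember only $(z_i,d_i)$. The dimension drops by $d_i(4n+4)-2$.
- If $z_i=0$ and $d_i\ge2$, we let the limit of $w(0)$ be arbitrary in $X$. The dimension drops by at least $8$.
- If $z_i=0$ and $d_i=1$, the limit of $w(0)$ lies on a line through the centre of the main component. The dimension drops by $2$.

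Hence $\mathcal M_j$ is a pseudocycle. For $F\in H_G^*(Y;\mathbb Q)$, or $F\in H_G^*(Y';\mathbb Q)$ if $j<m$, let $I_j(F)\in\mathbb Q[t]$ be the push-forward of $\mathrm{ev}^*F$ to $\mathbb C\mathrm P^N$. The solutions of degree zero are deformations of constant maps, so $I_0(f\otimes y)=m!\,t^m\int_Mfy$.

*Step 3: the recursion.* We claim that
$$jt\,I_j(F)=I_j(\omega F)+I_{j-1}(QF),\qquad 1\le j\le m,\tag{10}$$
where $Q$ acts on the factor $X$ of $Y'$. This is a version for discs of Givental's relation [Gi], and we prove it by moving a marked point, as in [SW].

Let $\mathcal M_j^+$ be the space of triples $(b,w,z)$ with $(b,w)\in\mathcal M_j$ and $w(z)\in C$. It represents $j[\mathcal M_j]$. The point $z$ is a section of the pull-back of $\mathcal D$, so its zeros compute the product with $t$.

Cut $\mathcal M^+_j$ down to a surface by a generic constraint. By the list above, the limits consist of a disc of degree $j-1$ with one line attached at $0$. The zeros of $z$ on the surface itself are the discs with $w(0)\in C$, and give $I_j(\omega F)$.

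At a limit, $z$ vanishes exactly when the new marked point lies on the line. The line then has three distinct special points, and $z$ is the gluing parameter, so the zero is simple. A line meets $C$ algebraically once. These zeros thus represent $\mathcal M_{j-1}\times_X\mathcal L$ and give $I_{j-1}(QF)$. This proves (10).

It follows that $I_m(F)=\sum\Psi_m(f_i,y_i)$ whenever $F$ restricts to $\sum f_i\otimes y_i$ on $Y'\simeq\Lambda_{m-1}\times X$.

*Step 4: proportionality.* The fibre dimension of $\mathcal M_m$ is $d=\lambda_m+8n-1$. Both sides of the proposition vanish unless $f\otimes y$ has degree $d-2$.

The set $Y\setminus Y'$ is a closed submanifold of codimension $\lambda_m$ which retracts to the graph of $K_m\to C$. By the Thom isomorphism, a class $\sum f_i\otimes y_i$ of degree $d-2$ extends to $Y$ exactly when $\sum\int_C\delta_m(f_i)y_i=0$. On such an extension $I_m$ vanishes for degree reasons. Therefore
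$$\operatorname{Res}\Psi_m(f,y)=c_m\int_C\delta_m(f)\,y$$
for some constant $c_m$.

*Step 5: the constant.* Let $x$ generate $H^d(\Lambda_m,\Lambda_{m-1};\mathbb Z)$. It is dual to the stable manifold $W_p$ of one point $p\in K_m$. Its integral $\iota x$ over $G$ is $\pm m\tau_m$ times the top class of $C$, hence a multiple of $t^{4n-1}\tau_m$. By (5) it is the coboundary of some $f'\in S_{m-1}$.

In the Cartan model, extend $f'$ to $\Lambda_m$ so that its differential is $\iota x$. Then $f=tf'-x$ is equivariantly closed on $\Lambda_m$, and
$$I_m(f)=\operatorname{Res}\Psi_m(f',1)=\pm m\,c_m.$$
On the other hand, $\pm I_m(f)$ counts the discs in one fibre of $\mathcal M_m$ with boundary in $W_p$. By Step 1, the only unperturbed such disc with $\mu_0=0$ is $w_p$. We show that it is a non-degenerate solution. Since $\mu_l$ is uniformly close to $\mu_0$, the count is then $\pm1$, and $c_m=\pm1/m$.

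Let $\dot w$ solve the linearized equation at $w_p$. The function $dr(\dot w)+i\alpha(\dot w)$ is holomorphic on $D\setminus0$ and imaginary on $\partial D$. Up to a constant factor, it is the logarithmic variation of the fibre coordinate $z^m$. So its pole has order at most $m$, and its principal part records the variation of $\mu_0$. If there is no pole, the function is an imaginary constant.

The projection $\zeta$ of $\dot w$ to $T_{c(p)}C$ satisfies $\partial_s\zeta+J(s,\theta)\partial_\theta\zeta=0$, with $J(s,\theta)$ compatible with $d\alpha$. Put
$$A(s)=\int_0^1d\alpha(\zeta,\partial_\theta\zeta)\,d\theta .$$
Then $A'=2\int|\partial_s\zeta|^2$ and $A(\infty)=0$. Let $\dot w^\perp$ be the normal part of the boundary value of $\dot w$. As $s\to0$, the projection of $\dot w$ to the contact distribution has horizontal and vertical parts tending to $\dot w^\perp$ and $\frac1m\nabla_\theta\dot w^\perp$. It follows that $mA(0)$ is the index form of $\dot w^\perp$. This is therefore non-positive, and zero only if $\zeta$ is constant.

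Consequently $\dot w=0$ if it has no pole and its boundary value lies in the positive space $T_pW_p$ of the Hessian. These are $2m+d$ linear conditions, and $2m+d=4n+m(4n+4)$ is the Fredholm index. Hence $w_p$ is regular and the constraints are transverse there. ∎

### 3.2. The cohomology rings

Write $e^2=\kappa v+\kappa'\omega^2$. The pull-back of $B$ to $UM$ is spin of rank $3$, so its first Pontryagin class is divisible by $4$. Hence $\kappa\in\mathbb Z$, and then $4\kappa'\in\mathbb Z$. Changing the sign of $u$ changes that of $\kappa$.

Let $P^1u=\varepsilon u^2$ modulo $3$. Applying $P^1$ to (4) and comparing coefficients of $e$ gives $\omega^3+\omega e^2=2\varepsilon\omega v$. Thus
$$\kappa\equiv2\varepsilon,\qquad\kappa'\equiv-1\pmod3.\tag{11}$$
In particular $\kappa'\ne0$. If $n\ge3$, then $P^1P^1u=2u^3\neq0$, so $\kappa\ne0$ as well.

Put $\Delta=\omega^2(\kappa v+\kappa'\omega^2)$, and define $a_j,b_j\in\mathbb Q[\omega,v]$ by
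$$(v+\sqrt\Delta)^j=a_j+b_j\sqrt\Delta .$$
Then $\delta_1(u^j)=\omega b_j$. At a common zero of $a_j$ and $b_j$ we have $v=\Delta=0$, hence $\omega=0$. So $a_j$ and $b_j$ are coprime. From $u^{n+1}=0$ and (1) we get $a_{n+1}=b_{n+1}=0$ on $C$. Counting dimensions,
$$H^*(C;\mathbb Q)=\mathbb Q[\omega,v]/(a_{n+1},b_{n+1}).\tag{12}$$

Since $X\setminus M\simeq C$, the class $v$ extends uniquely to $X$, and it restricts to $u$ on $M$. The exact sequence $0\to H^{*-2}(C)\to H^*(X)\to H^*(M)\to0$ gives $H^*(X;\mathbb Q)=\mathbb Q[\omega,v]/I$, where
$$I\subset(a_{n+1},b_{n+1}),\qquad I\cap(\omega)=\omega\,(a_{n+1},b_{n+1}),\qquad I+(\omega)=(\omega,v^{n+1}).\tag{13}$$
The only relation of degree at most $4n+2$ is thus $\omega b_{n+1}$.

The class dual to $M$ vanishes on $C$ and restricts to $\pm(n+1)u^n$ on $M$. It is therefore $\pm b_{n+1}$, and
$$\int_Xv^nb_{n+1}=\pm1,\qquad\int_Xb_{n+1}^2=\pm(n+1).\tag{14}$$

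We use indices $1,2$ for the two factors of $X\times X$. By the Leray–Hirsch theorem, on the universal line we have $v=h'+h\omega$, with $h,h'$ pulled back from the space of lines. Let $\epsilon_j\in H^{4n-2+2j}(X\times X;\mathbb Q)$ be the push-forward of $h^j$ from $\mathcal L$. Then
$$(v_2-v_1)\,\epsilon_j=(\omega_2-\omega_1)\,\epsilon_{j+1}.\tag{15}$$

The classes $\epsilon_0$ and $\epsilon_1$ lie below the degrees of the relations, so they are polynomials. For $m=1$, Proposition 3.1 reads $\int_Mu^aQ(\omega y)=\pm\int_X\omega^2b_a\,y$. Hence
$$\epsilon_0|_{\omega_1=0}=\pm\,\omega_2\sum_{a=1}^nv_1^{n-a}\,b_a(\omega_2,v_2).\tag{16}$$

**Lemma 3.2.** *There is $R\in I$ of degree $4n+4$ with $\partial_vR=\partial_\omega(\omega b_{n+1})$.*

*Proof.* Put $P=\omega b_{n+1}$. By (15), the polynomial $(v_2-v_1)\epsilon_0-(\omega_2-\omega_1)\epsilon_1$ is a linear combination of $P(\omega_1,v_1)$ and $P(\omega_2,v_2)$. It vanishes on the diagonal, so it equals $c\,(P(\omega_2,v_2)-P(\omega_1,v_1))$. Differentiating gives, on the diagonal,
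$$\epsilon_0=c\,\partial_vP,\qquad\epsilon_1=-c\,\partial_\omega P.$$
By (16) and symmetry, the coefficient of $\omega v^{n-1}$ in $\epsilon_0$ there is $\pm n(n+1)$. So $c\ne0$.

Now take $j=1$ in (15) and put $\omega_1=\omega_2=\omega$. In the same way, $(v_2-v_1)\epsilon_1=R_1(\omega,v_2)-R_1(\omega,v_1)$ for some $R_1\in I$. Thus $\epsilon_1=\partial_vR_1$ on the diagonal, and we take $R=-R_1/c$. ∎

**Lemma 3.3.** *We have $\kappa=\pm1$, $\kappa'=-\frac14$ and $I=(a_{n+1},\omega b_{n+1})$. The ring $H^*(X;\mathbb Q)$ is that of $\mathrm{Gr}_2(\mathbb C^{2n+2})$, with $\omega$ the hyperplane class.*

*Proof.* Put $\omega=1$ and write $R=\beta_1a_{n+1}+(\beta_2v+\beta_3)b_{n+1}$. By Euler's identity, Lemma 3.2 becomes
$$\partial_vR=(2n+1)b_{n+1}-2v\,\partial_vb_{n+1}.\tag{17}$$
We first show that
$$\beta_1=1,\qquad\beta_2=0,\qquad\kappa'=-\kappa^2/4.\tag{18}$$

*Case I: $n\ge3$.* From the definition,
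$$b_{n+1}=a_n+vb_n,\qquad \partial_va_{n+1}=(n+1)\big(a_n+\tfrac\kappa2b_n\big),$$
$$\Delta\,\partial_vb_{n+1}=\tfrac{n\kappa}2a_n+\big((n+1)\Delta-\tfrac\kappa2v\big)b_n .$$
Put $l=(\beta_2+2)v+\beta_3$ and $\beta=\beta_2-2n-1$. Multiplied by $\Delta$, equation (17) reads
$$\Big[\big((n+1)\beta_1+\beta\big)\Delta+\tfrac{n\kappa}2l\Big]a_n+\Big[\big(\tfrac{(n+1)\kappa}2\beta_1+\beta v\big)\Delta+l\big((n+1)\Delta-\tfrac\kappa2v\big)\Big]b_n=0.$$
The polynomial $a_n$ has degree $n\ge3$ in $v$ and is coprime to $b_n$. So both brackets vanish.

The first gives $l=\lambda\Delta$ with $\lambda\kappa=\beta_2+2$. Dividing the second by $\Delta$, we find
$$\beta=-(n+\tfrac12)\lambda\kappa,\qquad \kappa\beta_1+2\lambda\kappa'=0.$$
Hence $\beta_2=0$ and $\lambda\kappa=2$. The first bracket now gives $\beta_1=1$, and (18) follows.

*Case II: $n=2$.* Here $b_3=3v^2+\Delta$ and $a_3=3vb_3-8v^3$. Comparing coefficients in (17) and eliminating $\beta_3$ gives
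$$\beta_1+3\beta_2=1,\qquad12\kappa'(7-4\beta_1)=\kappa^2(7-16\beta_1).\tag{19}$$
Let $g_j=\int_X\omega^{8-2j}v^j$ and $\varepsilon'=\int_Xv^2b_3=\pm1$. By (13),
$$g_3=0,\quad 3g_2+\kappa g_1+\kappa'g_0=0,\quad\kappa g_2+\kappa'g_1=0,\quad3g_4+\kappa'g_2=\varepsilon'.$$
The basis $\omega^4,\omega^2v,v^2$ differs from an integral basis of $H^8(X)$ by a unipotent matrix. Its Gram determinant is $-\varepsilon'g_2^2/\kappa'$. So $4\kappa'=\pm(2g_2)^2$, and $2g_2$ is an integer.

The relation $\int_XvR=0$ gives $8\beta_1\kappa'g_2=-\varepsilon'$, so $\beta_1=k^{-3}$ for an integer $k$. Also $\kappa^2=\pm\kappa'g_1^2$. Thus (19) becomes
$$\pm(2g_1)^2=48+\frac{576}{7k^3-16},\qquad 2g_1\in\mathbb Z.$$
The fraction is an integer only for $k=1$ and $k=-2$, as $k\neq0$. For $k=-2$ the right-hand side is $40$, which is impossible. Hence $k=1$, and (18) follows.

In both cases $a_{n+1}\in I$, so (13) gives $I=(a_{n+1},\omega b_{n+1})$. Substitute $\omega=y_1+y_2$ and $v=\kappa(y_1^2+y_2^2)/2$. Then $I$ becomes the ideal generated by the complete symmetric polynomials of degrees $2n+1$ and $2n+2$. This is the ideal of the Grassmannian.

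The class $\kappa^{-n}b_{n+1}$ is the alternating sum of the $n+1$ Schubert classes of middle degree, and these are orthonormal. By (14), $\int_X=\pm\kappa^{-2n}\int_{\mathrm{Gr}}$. In particular
$$\int_X\omega^{4n}=\frac{\kappa^{-2n}}{2n+1}\binom{4n}{2n}$$
is an integer. A prime power dividing $\binom{4n}{2n}$ is at most $4n<2^{2n}$. Hence $\kappa=\pm1$. ∎

Choose the sign of $u$ so that $\kappa=1$. Together with (11) and (12), this proves Theorem 2.3(a).

### 3.3. The count of lines

**Lemma 3.4.** *Let $H=H^*(\mathrm{Gr}_2(\mathbb C^{2n+2});\mathbb Q)$. Suppose that classes $\epsilon_j\in H\otimes H$ of degree $4n-2+2j$, $j\ge0$, satisfy (15). If the polynomial $\epsilon_0$ is divisible by $\omega_1\omega_2$, then $\epsilon_0=0$.*

*Proof.* Suppose not. Put $\psi=\omega_2-\omega_1$ and write $\epsilon_0=\psi^l\omega_1\omega_2\,g$, where $\bar g=g|_{\psi=0}\in\mathbb Q[\omega,v_1,v_2]$ is non-zero. It has degree $4n-6-2l$.

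A sign automorphism of the first factor turns $\psi$ into a Kähler class. So $\psi$ is injective in degrees below $8n$. By induction, (15) gives $\epsilon_l=(v_2-v_1)^l\omega_1\omega_2\,g$, and then
$$(v_2-v_1)^{l+1}\omega^2\bar g=0\quad\text{in }(H\otimes H)/\psi.\tag{20}$$

Let $g_j=\int\omega^{4n-2j}v^j$. On polynomials of degree $8n$ in $\omega,v_1,v_2$, define a linear form by
$$T(\omega^av_1^jv_2^k)=g_jg_k.$$
On multiples of a fixed $v_2^k$ by polynomials in $\omega,v_1$, it is $g_k$ times integration against $\omega^{2k}$. So $T$ kills the relations of the first factor, and likewise those of the second.

The matrix $(g_{j+k})_{0\le j,k\le n}$ is the middle intersection form of the Grassmannian, which is positive definite. So is its tensor square. Hence $T(P^2)>0$ for every non-zero polynomial $P$ of degree $4n$. Take
$$P=(v_2-v_1)^{(l+1)/2}\omega^2\bar g\quad(l\text{ odd}),\qquad P=(v_2-v_1)^{l/2+1}\omega\bar g\quad(l\text{ even}).$$
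Then $P$ has degree $4n$, and $P^2$ is a multiple of the left-hand side of (20). This is a contradiction. ∎

By Lemma 3.3, the rings $H^*(X;\mathbb Q)$ for $M$ and for $\mathbb H\mathrm P^n$ are identified, together with their integrals and their restrictions to $C$ and to the zero section. By (16) and symmetry, one of the classes $\epsilon_0\pm\epsilon_0^0$ is divisible by $\omega_1\omega_2$. Lemma 3.4 gives $Q=\pm Q^0$, and hence $\Psi_m=\pm\Psi_m^0$ for all $m$.

Assume inductively that $S_{m-1}=S^0_{m-1}$. The restriction $H^*(X)\to H^*(C)$ is onto, so Proposition 3.1 and Poincaré duality give $\delta_m=\pm\delta_m^0$. Thus $S_m=S^0_m$. The sign is positive for $m=1$, and for $m\ge2$ it is absorbed into $\tau_m$. This proves Theorem 2.3(b). ∎
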